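\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}

\title{Pseudorandomness for polytopes: the right amount of independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much independence is needed to fool an intersection of $m$ halfspaces over $\cube$? The published upper bounds are polynomial in $m$. We determine the answer for constant error, up to powers of $\log\log m$:
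\begin{itemize}
\item Every $\tilde O(\delta^{-4}\log^2m)$-wise independent distribution fools every intersection of $m$ halfspaces with error $\delta$. The weights are arbitrary.
\item There are an intersection of $m$ halfspaces and an $\tilde\Omega(\log^2m)$-wise independent distribution that fails to fool it with error $0.8$.
\end{itemize}
The first result gives a generator with seed-length $\tilde O(\delta^{-4}\log^2m)\cdot\log n$. The bound available for the generator of O'Donnell, Servedio and Tan has exponent slightly above six in $\log m$.

The proof replaces the maximum of the constraints by a tree of soft maxima. It then compares two distributions through weighted $L^2$ bounds for a low-degree operator that varies from point to point. It uses no invariance principle or switching lemma.
\end{abstract}

\section{Introduction}

Unconditional derandomization asks which tests cannot distinguish a simple distribution from the uniform one. The simplest candidate is a distribution in which every $k$ bits are uniform. Such distributions are cheap to sample, and they fool surprisingly rich classes. Polylogarithmic $k$ suffices for DNFs and constant-depth circuits \cite{Baz,Raz,Bra}, and $k=\tilde O(1/\delta^2)$ suffices to fool a halfspace with error $\delta$ \cite{DGJSV}.

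For a single halfspace, the search for short seeds is nearly complete. Improving on Meka and Zuckerman \cite{MZ}, Gopalan, Kane and Meka \cite{GKM14} obtained seed-length $\tilde O(\log(n/\delta))$ for the Chernoff bound and for signed majorities. They later extended this to all halfspaces \cite{GKM15}.

Much less is known about \emph{polytopes}. By an $m$-facet polytope we mean a set
\[P=\{x\in\cube:\ \ip{w_j}{x}\le\theta_j\text{ for all }j\in[m]\}.\]
Polytopes generalize both halfspaces and CNFs. O'Donnell, Servedio and Tan \cite{OST} fooled them with seed-length $\mathrm{poly}(\log m,1/\delta)\cdot\log n$, using a generator built from hashing, independent seeds for many buckets, and a generator for CNFs. For bounded independence alone, the bounds in the literature are polynomial in $m$ \cite{DKN,GOWZ}.

The question also has an algorithmic side. A Chernoff bound is usually followed by a union bound over many constraints, which only helps when the failure probabilities have a small sum. A generator for polytopes preserves the probability that all constraints hold, whatever that probability is. In particular, one fixed set of points approximately counts the solutions of every $0/1$ integer program with $m$ constraints.

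\subsection{Our results}

We write $\mu$ for the uniform distribution on $\cube$ and put $L=\ln(3m)$. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in its argument.

\begin{definition}
A distribution $\nu$ on $\cube$ is \emph{$k$-wise independent} if every set of at most $k$ coordinates is uniform under $\nu$. It \emph{$\delta$-fools} a set $P$ if $|\nu(P)-\mu(P)|\le\delta$.
\end{definition}

\subsubsection*{Fooling polytopes}

\begin{thm}\label{th:main}
There is a constant $C$ such that the following holds for all $m,n\ge1$ and $\delta\in(0,1/2)$. If
\[k\ge C\,\delta^{-4}L^2\ln^{14}(3L/\delta),\]
then every $k$-wise independent distribution on $\cube$ $\delta$-fools every $m$-facet polytope.
\end{thm}

By Fact~\ref{fact:kwise} below, this has two immediate consequences.

\begin{cor}\label{cor:prg}
There is an explicit generator with seed-length $\tilde O(\delta^{-4}\log^2m)\cdot\log n$ that $\delta$-fools all $m$-facet polytopes. Moreover, for every such polytope $P$ there are polynomials $q^-\le\one_P\le q^+$ of degree $\tilde O(\delta^{-4}\log^2m)$ with $\E_\mu[q^+-q^-]\le2\delta$.
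\end{cor}

For comparison, the explicit bound for the generator of \cite{OST} given in \cite{QYZZ} is $\tilde O(\delta^{-2-\eta}\log^{6+\eta}m\cdot\log n)$, for any fixed $\eta>0$. At constant error, Corollary~\ref{cor:prg} gives seed-length $o(n)$ for up to $\exp(n^{1/2-\eta})$ facets.

\subsubsection*{Optimality}

At constant error, polytopes are approximated in $L^2$ by polynomials of degree $O(\log m)$ \cite{KOS,Kan}. One might therefore expect $O(\log m)$-wise independence to be enough. It is not, and the exponent in Theorem~\ref{th:main} is the right one.

\begin{thm}\label{th:lower}
There is a constant $c>0$ such that for every large $m$ there are an integer $n$, an $m$-facet polytope $P\subseteq\cube$, and a $k$-wise independent distribution $\nu$ with
\[k\ge c\,(\log m/\log\log m)^2,\qquad \mu(P)\ge0.9,\qquad \nu(P)\le0.1 .\]
\end{thm}

Two things are not achieved here. We do not reach the optimal seed-length $O(\log(mn/\delta))$, and Theorem~\ref{th:lower} shows that $k$-wise independence alone cannot reach it. Also, our dependence on $\delta$ is worse than that of \cite{OST}.

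\subsection{Other related work}

Before \cite{OST}, seed-length polylogarithmic in $m$ was known for regular halfspaces \cite{HKM} and for low-weight halfspaces \cite{ST}. Chattopadhyay, De and Servedio \cite{CDS} gave a generator for Gaussian space. Qin, Yao, Zhao and Zhou \cite{QYZZ} recently extended the analysis of \cite{OST} to thresholds of halfspaces. Sandwiching polynomials also drive testable learning. In that setting Klivans, Stavropoulos and Vasilyan \cite{KSV} obtained degree $\tilde O(m^3)$ for Gaussian polytopes.

Several of our ingredients have predecessors.
\begin{itemize}
\item Nested soft maxima are familiar from Guerra's bound for spin glasses \cite{Gue}.
\item Clustering vectors by passing them through a noisy channel is a form of chaining. It is close in spirit to \cite{vH,Zad,LZ}, and our clipping resembles Talagrand's chopping maps.
\item Lemma~\ref{lem:twopoint} adapts the contraction principle \cite{LT} and the infimum-convolution inequalities of \cite{Mau,BG}.
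\item Conjugating a semigroup by exponential weights is Davies' method \cite{Dav}. Complex noise rates are used for polynomial approximation on the cube in \cite{EI}.
\item Lemma~\ref{lem:LO} is a variant of the Littlewood--Offord theorem of \cite{OST}. Aronow and Lopatto \cite{AL} derive a similar estimate from Kane's theorem.
\item The lower bound uses the smoothing property of discrete Gaussians \cite{MR}.
\end{itemize}

\subsection{Overview of our proofs}

\subsubsection*{Fooling soft maxima}

Let $V$ be a real function and let $\nu$ be $k$-wise independent. Suppose a linear map $\mathcal B:L^2(\mu)\to L^2(\nu)$ fixes constants and has norm close to $1$. Suppose also that it is bounded when both measures are multiplied by $e^V$. Then $\mathcal B\one_{V\le s}$ is tiny wherever $V$ is well above $s$, so $\mathcal B\one_{V>s}$ is close to $1$ there. Comparing norms shows that $V$ is not much more likely to be large under $\nu$ than under $\mu$.

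A smooth truncation to low degree is such a map when $V$ is linear with small coefficients. Large coefficients break it, and we repair this by leaving the offending coordinates untouched. Which coordinates offend depends on the point, so we prove a maximal inequality over all small sets of frozen coordinates.

Weighted bounds survive adding weights and taking their geometric means. These two operations generate the trees of soft maxima that we call \emph{cascades}.

\subsubsection*{Approximating a polytope}

Scale the constraints $\Theta_j(x)\le0$ so that their normals, after clipping large entries, have length $\gamma$. The independence we need will be about $\gamma^2$. The function $\Theta=\max_j\Theta_j$ must be known to within about $\gamma/\sqrt L$. A single soft maximum $\ln\sum_je^{\Theta_j}$ can be off by $L$, which would force $\gamma^2\approx L^3$.

A cascade does better by using sharper soft maxima among facets with nearby normals. To group the facets, we resample each coordinate with probability $t$ and bias the outcome towards one facet. Once $t\gamma^2\approx L$, the outcome identifies the normal of that facet to within $\gamma/2$. The price of this grouping is the drift $t\gamma\sqrt L$ caused by the noise. We can afford it when $t\approx1/L$, that is, when $\gamma^2\approx L^2$.

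\subsubsection*{The lower bound}

In dimension $D$, a Gaussian restricted to a suitable lattice has almost the right moments up to order $cD^2$. Yet a typical Gaussian point is far from that lattice. A polytope with $e^{O(D\log D)}$ facets can notice the difference.

\section{Preliminaries}\label{sec:prelim}

We use the following notation.
\begin{itemize}
\item Functions on $\cube$ may be complex-valued. We write $\|f\|_\nu=(\E_\nu|f|^2)^{1/2}$ and $\chi_S(x)=\prod_{i\in S}x_i$. For numerical $p$, $\|f\|_p$ is the $L^p(\mu)$ norm.
\item For $a\in\R^n$, $|a|$ is the Euclidean norm, and $\clip(a)$ replaces each entry by the nearest point of $[-1,1]$.
\item We put $\|a\|_*=|\clip(a)|$. This quantity satisfies the triangle inequality, and at most $\|a\|_*^2$ entries of $a$ exceed $1$ in absolute value. For an affine function, $\|\cdot\|_*$ refers to its linear part.
\item Constants in $O(\cdot)$ are absolute.
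\end{itemize}

\begin{fact}[\cite{ABI,Baz}]\label{fact:kwise}
A $k$-wise independent distribution on $\cube$ can be sampled explicitly from $O(k\log n)$ bits. For every real function $f$, the minimum of $\E_\nu f$ over $k$-wise independent $\nu$ equals the maximum of $\E_\mu q$ over polynomials $q\le f$ of degree at most $k$.
\end{fact}

\subsection{Basic Results}

We quote three results. The three lemmas after them are proved in Appendix~\ref{sec:app}.

\begin{thm}[Kane \cite{Kan}]\label{th:kane}
Let $P\subseteq\{\pm1\}^q$ be an $m$-facet polytope. For uniform $x$, the expected number of coordinates whose flip changes $\one_P(x)$ is $O(\sqrt{qL})$.
\end{thm}

\begin{lem}[Hypercontractivity, see \cite{ODo}]\label{lem:hyper}
A real polynomial $b$ of degree $d$ satisfies $\|b\|_p\le(p-1)^{d/2}\|b\|_2$ for $p\ge2$, and $\|b\|_2\le e^d\|b\|_1$. The same holds under the Gaussian measure.
\end{lem}

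\begin{lem}[Stein--Weiss \cite{SW}]\label{lem:SW}
Let $\mathcal B$ be a linear map between the complex functions on two finite measure spaces. Suppose that $\int e^{u}|\mathcal Bg|^2\le M^2\int e^{v}|g|^2$ for all $g$, both for $(u,v)=(u_0,v_0)$ and for $(u,v)=(u_1,v_1)$. Then the same holds for $(u,v)=(\frac{u_0+u_1}2,\frac{v_0+v_1}2)$.
\end{lem}

The next lemma says that bounded independence respects exponential weights, away from a rare event.

\begin{lem}\label{lem:transfer}
Let $\ell(x)=\ip ax$, let $R\ge7200\max(1,|a|^2)$ be an integer, and let $\nu$ be $4R$-wise independent. Put $T=\{|\ell|\le R/5\}$. Then $\nu(T^c)\le e^{-4R}$, and every polynomial $b$ of degree at most $R$ satisfies
\[\|\one_Te^\ell b\|_\nu\le4\|e^\ell b\|_\mu .\]
\end{lem}

\begin{lem}\label{lem:LO}
Let $\Theta_1,\dots,\Theta_m$ be affine, let $\Theta=\max_j\Theta_j$, and let $r,\gamma\ge1$. For uniform $x$, the probability that $|\Theta(x)|\le r$ and that the maximum is attained by some $j$ with $\|\Theta_j\|_*\ge\gamma$ is $O(r\sqrt L/\gamma)$.
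\end{lem}

\begin{lem}\label{lem:twopoint}
Let $\zeta_1,\dots,\zeta_n$ be independent and of mean zero. Suppose that each takes two values in $[-2,2]$, one of them with probability $p\le1/4$. Let $u_j\in[-1,1]^n$, for $j$ in a finite set. Let $b=(b_j)$ be a finitely supported random vector independent of $\zeta$.
\begin{enumerate}
\item[(a)] If $\varphi_1,\dots,\varphi_n$ are nondecreasing and $1$-Lipschitz, then for $s\ge0$,
\[\E\max_j\Big[b_j+s\sum_i\varphi_i(u_{ji})\zeta_i\Big]\le\E\max_j\big[b_j+s\ip{u_j}\zeta\big].\]
\item[(b)] For $0\le\rho\le1/4$,
\[\ln\E_\zeta\exp\Big(\E_b\max_j\Big[b_j+\sum_i\ln(1+\rho u_{ji}\zeta_i)\Big]\Big)\le\E\max_j\big[b_j+3\rho\ip{u_j}\zeta\big].\]
\end{enumerate}
\end{lem}

\section{Fooling cascades}\label{sec:cascade}

\begin{definition}
A \emph{cascade} of depth $h\ge1$ is a finite rooted tree with all leaves at depth $h$, together with an affine function $V_\alpha$ for each leaf $\alpha$. For an internal node $v$ at depth $l$, put
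\[V_v=2^{-l}\ln\sum_{u\text{ child of }v}\exp(2^lV_u).\]
The \emph{value} $V$ of the cascade is the function at the root. For $\Gamma\ge1$, the cascade is \emph{$\Gamma$-tame} if:
\begin{itemize}
\item it has at most $e^{\Gamma^2}$ nodes;
\item $\|V_\alpha\|_*\le\Gamma$ for every leaf $\alpha$;
\item $\|2^l(V_\alpha-V_{\alpha'})\|_*\le\Gamma$ whenever $\alpha$ and $\alpha'$ lie below a common node at depth $l$.
\end{itemize}
\end{definition}

\begin{thm}\label{th:cascade}
For $h,\Gamma\ge1$ and $\eps\in(0,1/2)$ there are
\[k=O\big(h^3\Gamma^2\eps^{-2}\log^4(h\Gamma/\eps)\big)\quad\text{and}\quad\Lambda=O(\log(h\Gamma/\eps))\]
with the following property. Let $V$ be the value of a $\Gamma$-tame cascade of depth $h$, and let $\mu_1,\mu_2$ be $k$-wise independent. Then for all $s\in\R$,
\[\mu_2(V>s+\Lambda)\le\mu_1(V>s)+\eps .\]
\end{thm}

We first build the operator and bound it against linear weights. We then extend the bound up the tree.

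Throughout this section, $W=\lceil(h+1)^3\Gamma^2\rceil$. Let $J$ be the least positive integer with $2^J\ge C_0W(J+1)^3/\eps^2$, where $C_0\ge3600$ is a large constant. Put
\[K=(J+1)2^J,\qquad\kappa=\frac1{20(J+1)},\qquad k=8K .\]

\subsection{A smooth degree cutoff}

\begin{lem}\label{lem:kernel}
There is a complex measure $\sigma$ on the curve $z=e^{-\kappa|\theta|+i\theta}$, $|\theta|\le\pi$, with
\[|d\sigma|\le Ke^{-2^J|\theta|/10}\,d\theta .\]
Its moments $\phi(d)=\int z^d\,d\sigma$, for integers $d\ge0$, satisfy $\phi(0)=1$, $0\le\phi\le1$, and $\phi(d)=0$ for $d>K$.
\end{lem}
\begin{proof}
Consider the Laurent polynomial
\[F(z)=\prod_{j=0}^J\Big(\frac{2+z^{2^j}+z^{-2^j}}4\Big)^{2^{J-j}}=\sum_{|d|\le K}F_dz^d .\]
Its coefficients are nonnegative and sum to $1$. Since $F\ge0$ on the unit circle, $F_d\le F_0$ for all $d$. Hence $F_0\ge1/(2K+1)$. Let $d\sigma=F(z)\,dz/(2\pi iF_0z)$. The curve winds once around $0$, so $\phi(d)=F_{-d}/F_0$, which has the stated properties.

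On the curve, the base of the $j$th factor is $\cos^2(u/2)$ with $u=2^j(\theta+i\kappa|\theta|)$. Its modulus is
\[\cos^2(\mathrm{Re}\,u/2)+\sinh^2(\mathrm{Im}\,u/2)\le e^{|\mathrm{Im}\,u|}.\]
Multiplying these bounds gives $|F|\le e^{\kappa K|\theta|}=e^{2^J|\theta|/20}$.

If $|\theta|\ge\pi2^{-J-1}$, then some $j$ has $2^j|\theta|\in[\pi/2,\pi]$. For this $j$ the base has modulus at most $0.6$ and the exponent is at least $2^J|\theta|/\pi$. So we gain a further factor $e^{-0.16\cdot2^J|\theta|}$. In both ranges of $\theta$ we get $|F|\le2e^{-2^J|\theta|/10}$, and the bound on $|d\sigma|$ follows.
\end{proof}

\subsection{Freezing coordinates}

For $H\subseteq[n]$, define a linear operator by
\[\A_H\chi_S=\phi(|S\setminus H|)\,\chi_S .\]
It fixes constants and annihilates degrees above $K+|H|$. It also commutes with multiplication by any function of the coordinates in $H$.

To handle all sets $H$ at once, define
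\[C_{U,z}\chi_S=\one_{U\subseteq S}\,(1-z)^{|U|}z^{|S|-|U|}\chi_S,\qquad C_U=\int C_{U,z}\,d\sigma(z).\]
Then $C_U$ annihilates degrees above $K+|U|$. Expanding $1=(z+(1-z))^{|S\cap H|}$ shows that $\A_H=\sum_{U\subseteq H}C_U$. By Cauchy--Schwarz, we have pointwise
\begin{equation}\label{eq:max}
\max_{|H|\le W}|\A_Hf|\le\sum_{r=0}^WQ_rf,\qquad\text{where}\quad Q_rf=\Big(\frac{W^r}{r!}\sum_{|U|=r}|C_Uf|^2\Big)^{1/2}.
\end{equation}
Each $(Q_rf)^2$ is a sum of squared moduli of polynomials of degree at most $2K$, and it does not involve $H$.

\begin{lem}\label{lem:tensor}
Let $\ell(x)=\ip ax$ with $\|a\|_\infty\le1/2$. Let $|z|<1$ and $0<\lambda\le(1-|z|^2)/(4|1-z|^2)$. Then
\[\sum_{U\subseteq[n]}\lambda^{|U|}\|e^\ell C_{U,z}f\|_\mu^2\le e^{4|a|^2/\lambda}\|e^\ell f\|_\mu^2 .\]
\end{lem}
\begin{proof}
The map $e^\ell f\mapsto(\lambda^{|U|/2}e^\ell C_{U,z}f)_U$ is a tensor product over the coordinates. Hilbert space operator norms multiply, so we may take $n=1$.

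Put $\omega=1-z$, $\Delta=1-|z|^2$, $g=e^{ax}f$, $u=xe^{ax}$ and $y=\E[gxe^{-ax}]$. The left side is
\[\|g-\omega yu\|_\mu^2+\lambda|\omega y|^2\|u\|_\mu^2 .\]
We have $\|u\|_\mu^2=1+2\sinh^2a\le2$, and likewise $|y|^2\le2\|g\|_\mu^2$. Also $\E[gu]=y+2\sinh(a)\E g$ and $2\,\mathrm{Re}\,\omega-|\omega|^2=\Delta$. Expanding, and using $2\lambda|\omega|^2\le\Delta/2$, the left side is at most
\[\|g\|_\mu^2-\tfrac\Delta2|y|^2+4|\omega\sinh a|\,|y|\,\|g\|_\mu+4|\omega|^2\sinh^2(a)\|g\|_\mu^2 .\]
The two middle terms sum to at most $8|\omega|^2\sinh^2(a)\|g\|_\mu^2/\Delta$. Since $\Delta\le1$, the total is at most $(1+3\sinh^2(a)/\lambda)\|g\|_\mu^2\le e^{4a^2/\lambda}\|g\|_\mu^2$.
\end{proof}

\begin{lem}\label{lem:square}
Let $\ell(x)=\ip ax$ with $\|a\|_\infty\le1/2$ and $|a|^2\le W$. Then
\[\|e^\ell Q_0f\|_\mu\le40(J+1)\|e^\ell f\|_\mu,\qquad\sum_{r=1}^W\|e^\ell Q_rf\|_\mu\le\eps\|e^\ell f\|_\mu .\]
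\end{lem}
\begin{proof}
On the curve, $1-|z|^2\ge1.7\kappa|\theta|$ and $|1-z|^2\le1.01\theta^2$. So for $\theta\ne0$, Lemma~\ref{lem:tensor} applies with $1/\lambda=3|\theta|/\kappa=60(J+1)|\theta|$. By Minkowski's inequality,
\[\|e^\ell Q_rf\|_\mu\le\|e^\ell f\|_\mu\int\frac{(W/\lambda)^{r/2}}{\sqrt{r!}}\,e^{2W/\lambda}\,|d\sigma| .\]
The choice of $J$ gives $3W/\lambda\le2^J|\theta|/20$. For $r=0$ the integral is therefore at most $40K/2^J=40(J+1)$.

Cauchy--Schwarz gives $\sum_{r\ge1}y^r/\sqrt{r!}\le\sqrt2\,ye^{y^2}$ for $y\ge0$. So the remaining integrals sum to at most
\[K\int\sqrt{120W(J+1)|\theta|}\;e^{-2^J|\theta|/20}\,d\theta=O\Big(\sqrt{W(J+1)^3/2^J}\Big).\]
This is at most $\eps$ when $C_0$ is large.
\end{proof}

We now pass from $\mu$ to the two given distributions. For a function $g$, let $g^\sharp=g\cdot d\mu_1/d\mu$. Put
\[\M g=\max_{|H|\le W}|\A_Hg^\sharp|,\qquad M=700(J+1).\]
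Since $\mu_1$ is $8K$-wise independent, $\A_H1^\sharp=1$ whenever $|H|\le W$.

\begin{prop}\label{prop:max}
\begin{enumerate}
\item[(a)] For every $g$, $\|\M g\|_{\mu_2}\le(1+\eps)\|g\|_{\mu_1}$.
\item[(b)] Let $\ell$ be as in Lemma~\ref{lem:square} and let $T\subseteq\{|\ell|\le2K/5\}$. For every $g$ supported on $T$,
\[\|\one_Te^\ell\M g\|_{\mu_2}\le M\|e^\ell g\|_{\mu_1}.\]
\end{enumerate}
\end{prop}
\begin{proof}
The function $\M g$ depends only on the Fourier coefficients of $g^\sharp$ of degree at most $2K$.

For (a), let $f$ be the part of $g^\sharp$ of degree at most $2K$. The characters of these degrees are orthonormal under $\mu_1$, so $\|f\|_\mu\le\|g\|_{\mu_1}$ by Bessel's inequality. Also $\|Q_rf\|_{\mu_2}=\|Q_rf\|_\mu$, and $\|Q_0f\|_\mu\le\|f\|_\mu$ because $0\le\phi\le1$. Now apply \eqref{eq:max} and Lemma~\ref{lem:square} with $\ell=0$.

For (b), use Lemma~\ref{lem:transfer} with $R=2K$. For every $b$ of degree at most $2K$,
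\[|\E_{\mu_1}[gb]|\le\|e^\ell g\|_{\mu_1}\|\one_Te^{-\ell}b\|_{\mu_1}\le4\|e^\ell g\|_{\mu_1}\|e^{-\ell}b\|_\mu .\]
By Hahn--Banach, some $f$ with $\|e^\ell f\|_\mu\le4\|e^\ell g\|_{\mu_1}$ has the same coefficients as $g^\sharp$ up to degree $2K$. Applying Lemma~\ref{lem:transfer} to each $C_Uf$ gives $\|\one_Te^\ell Q_rf\|_{\mu_2}\le4\|e^\ell Q_rf\|_\mu$. Now apply \eqref{eq:max} and Lemma~\ref{lem:square}.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{th:cascade}]
For each node $v$, let $B_v$ be the function at one fixed leaf below $v$. A leaf counts as lying below itself. Define affine functions $\ell_v$ as follows. At the root, $\ell_v=B_v$. If $u$ is a child of a node $v$ at depth $l$, then $\ell_u=\ell_v+2^l(B_u-B_v)$.

For $v$ at depth $l$, put $w_v=\ell_v+2^l(V_v-B_v)$. Then $w_v=V$ at the root and $w_v=\ell_v$ at a leaf. For an internal node, the definition of $V_v$ becomes
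\begin{equation}\label{eq:rec}
e^{w_v}=\sum_{u\text{ child of }v}e^{(\ell_u+w_u)/2}.
\end{equation}

By tameness, $\|\ell_v\|_*\le(h+1)\Gamma$. Let $H_v$ be the set of coordinates whose coefficient in $\ell_v$ exceeds $1$ in absolute value. Then
\[e^{\ell_v(x)/2}=e^{\ip{a_v}x}\psi_v(x),\]
where $\|a_v\|_\infty\le1/2$, $|a_v|^2\le W$, and $\psi_v$ depends only on the coordinates in $H_v$. For a leaf $\alpha$, let $H(\alpha)$ be the union of the sets $H_v$ along the path from the root to $\alpha$. Then $|H(\alpha)|\le W$.

Let $T$ be the set where $|\ip{a_v}x|\le2K/5$ for all $v$. By Lemma~\ref{lem:transfer}, $\mu_i(T^c)\le e^{\Gamma^2-8K}\le\eps^2$ for $i=1,2$.

Given $x$, walk down the tree, moving from $v$ to its child $u$ with probability $e^{(\ell_u(x)+w_u(x))/2-w_v(x)}$. These probabilities sum to $1$ by \eqref{eq:rec}. Let $\pi_v(x)$ be the law of the leaf reached from $v$. Say that a function $w$ is \emph{controlled at $v$} if every $g$ supported on $T$ satisfies
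\[\E_{x\sim\mu_2}\Big[\one_T(x)\,e^{w(x)}\E_{\alpha\sim\pi_v(x)}\big|\A_{H(\alpha)}g^\sharp(x)\big|^2\Big]\le M^2\,\E_{\mu_1}\big[e^w|g|^2\big].\]

First, $\ell_v$ is controlled at $v$. Indeed, every leaf $\alpha$ below $v$ has $H(\alpha)\supseteq H_v$. So $|\psi_v\A_{H(\alpha)}g^\sharp|\le\M(\psi_vg)$, and Proposition~\ref{prop:max}(b) applies.

Next, $w_v$ is controlled at $v$, by induction from the leaves. For each child $u$ of $v$, both $\ell_u$ and $w_u$ are controlled at $u$. These two bounds concern the same linear map, whose values are functions of the pair $(x,\alpha)$. By Lemma~\ref{lem:SW}, $(\ell_u+w_u)/2$ is controlled at $u$. Summing over $u$ and using \eqref{eq:rec} completes the induction.

Finally, draw $x\sim\mu_2$ and then $\alpha\sim\pi_{\rm root}(x)$, and put $\mathcal Bg=\A_{H(\alpha)}g^\sharp(x)$. Let
\[g=\one_T\one_{V\le s},\qquad E=T\cap\{V>s+\Lambda\},\qquad\Lambda=2\ln(M/\eps).\]
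Since $V$ is controlled at the root, $\|\one_E\mathcal Bg\|\le Me^{-\Lambda/2}=\eps$. Since $\mathcal B1=1$, Proposition~\ref{prop:max}(a) gives
\[\sqrt{\mu_2(E)}\le\|\one_E\mathcal Bg\|+\|\mathcal B(1-g)\|\le\eps+(1+\eps)\sqrt{\mu_1(V>s)+\eps^2}.\]
Hence $\mu_2(V>s+\Lambda)\le\mu_1(V>s)+O(\eps)$. Dividing $\eps$ by a constant proves the theorem.
\end{proof}

\section{Fooling polytopes}\label{sec:poly}

In this section we prove Theorem~\ref{th:main}.

\subsection*{Proof overview}

We build two random cascades $V^1$ and $V^{1/2}$ that approximate $\Theta$ and $\Theta/2$, where $\Theta$ is the largest constraint. They overestimate only slightly under $\mu$, and they rarely underestimate at any fixed point. With Theorem~\ref{th:cascade}, this shows that $\nu$ does not violate the constraints too often.

For the opposite inequality we must know that $V^1$ does not overestimate under $\nu$ either. The second cascade certifies this through the pointwise bound $\Theta\ge2V^1-2V^{1/2}$.

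Fix $\eps\in(0,1/10)$ and a large constant $C_1$. Put
\[\gamma=\frac{C_1L\ln(L/\eps)}\eps,\qquad h=\lceil\log_2L\rceil,\qquad\rho=\frac1{12h},\qquad t=\frac{240L}{\rho^2\gamma^2},\qquad N=\Big\lceil\frac{16e^{480L}}\eps\Big\rceil .\]
Since $h=O(\ln(L/\eps))$, we have $t\le1/2$ for large $C_1$.

\subsection{Scaling the facets}

Write $P=\{\Theta\le0\}$, where $\Theta=\max_j\Theta_j$ and $\Theta_j(x)=\ip{a_j}x-\theta_j$. By raising the thresholds slightly, we may assume that no $\Theta_j$ vanishes on the cube.

We rescale each constraint as follows. If $a_j$ has more than $\gamma^2$ nonzero entries, scale $\Theta_j$ so that $\|a_j\|_*=\gamma$. Otherwise $\|a_j\|_*\le\gamma$ at every scale, and we scale so that $|\Theta_j|>3\gamma^2$ on the cube. Lemma~\ref{lem:LO}, applied to the functions $\Theta_j-y$, then gives
\begin{equation}\label{eq:anti}
\mu(|\Theta-y|\le r)=O(r\sqrt L/\gamma)\qquad\text{for }|y|\le\gamma^2\text{ and }1\le r\le\gamma^2 .
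\end{equation}

Let $\eta\in\{0,\pm1\}^n$ have independent entries, each equal to $1$ with probability $t/2$ and to $-1$ with probability $t/2$. For $x\in\cube$, put
\[\zeta_i=\zeta_i(x,\eta)=\eta_i-(|\eta_i|-t)x_i .\]
Thus $\zeta_i=(t-2)x_i$ with probability $t/2$, and $\zeta_i=tx_i$ otherwise. For fixed $x$, these variables have mean zero and variance at most $2t$, and Lemma~\ref{lem:twopoint} applies to them. With $\bar a_j=\clip(a_j)$, define
\[\tilde\Theta(x)=\E_\eta\max_j\big[\Theta_j(x)+\ip{\bar a_j}\zeta\big].\]

\begin{lem}\label{lem:drift}
At every point, $0\le\tilde\Theta-\Theta\le\gamma\sqrt{2L}$. Moreover, $\E_\mu[\tilde\Theta-\Theta]\le t\gamma\sqrt{2L}$.
\end{lem}
\begin{proof}
Jensen's inequality gives $\tilde\Theta\ge\Theta$. Each $\zeta_i$ ranges over an interval of length $2$, and $|\bar a_j|\le\gamma$. So Hoeffding's lemma gives $\E\max_j\ip{\bar a_j}\zeta\le\gamma\sqrt{2L}$. In the same way, $\E_\mu\max_j\ip{\bar a_j}x\le\gamma\sqrt{2L}$.

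We have $\zeta=x'-x+tx$, where $x'$ is $x$ with each coordinate flipped with probability $t/2$. It therefore suffices to show that
\[\E\max_j\big[\ip{a_j-\bar a_j}x+\ip{\bar a_j}{x'}-\theta_j\big]\le\E_\mu\Theta .\]
Fix all coordinates of $x$ and $x'$ except the $i$th. The maximum has the form
\[\Phi(x_i,x_i')=\max_j[b_j+r_jx_i+s_jx_i'],\]
where $r_j$ and $s_j$ are nondecreasing functions of $a_{ji}$ with sum $a_{ji}$. Hence $|r_j-r_{j'}|+|s_j-s_{j'}|=|a_{ji}-a_{j'i}|$, and
\[\Phi(1,-1)+\Phi(-1,1)\le\max_{j,j'}\big[b_j+b_{j'}+|a_{ji}-a_{j'i}|\big]=\Phi(1,1)+\Phi(-1,-1).\]
So replacing $x_i'$ by $x_i$ cannot decrease the expectation. Do this for every $i$.
\end{proof}

\subsection{Building the cascades}

For $u\in[-1,1]^n$, define
\[Z_u(x,\eta)=\prod_i(1+\rho u_i\zeta_i).\]
For fixed $x$, this is a probability density with respect to the law of $\eta$. We record three properties.
\begin{enumerate}
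\item[(Z1)] If $|u|\le\gamma$, then $\E_\eta Z_u^2\le e^{2t\rho^2\gamma^2}=e^{480L}$.
\item[(Z2)] Under the density $Z_u$, the $\eta_i$ are independent with $\E\eta_i=t\rho u_i$ and $\E\eta_i^2\le2t$. This holds for every $x$.
\item[(Z3)] For fixed $\eta$, the function $\ln Z_u$ is affine in $x\in\cube$. Its $i$th coefficient is a $3\rho$-Lipschitz function of $u_i$ that depends only on $\eta_i$ and vanishes at $0$.
\end{enumerate}
Here (Z2) follows from $\E[\eta_i\zeta_i]=t$, and (Z3) from differentiating $\ln(1+\rho u_i\zeta_i)$ in $u_i$.

We grow a random tree. Each node at depth at most $h$ carries a nonempty set $I\subseteq[m]$ of \emph{live} indices. For each $j\in I$ it also carries a vector $u_j\in[-1,1]^n$ with $|u_j|\le\gamma$, and an affine function $Y_j$. At the root, $I=[m]$, $u_j=\bar a_j$ and $Y_j=0$.

A node at depth $l<h$ gets $N$ children, each made from a fresh sample $\eta$. Let $i\in I$ minimize $|u_i-\eta/(t\rho)|$, with ties broken by index. The child carries
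\[I'=\{j\in I:|u_j-u_i|\le\gamma/2\},\qquad u_j'=\clip\big(2(u_j-u_i)\big),\qquad Y_j'=Y_j+2^{-l}\ln\frac{Z_{u_j}(\cdot,\eta)}N .\]
A node at depth $h$ gets one leaf for each $j\in I$.

For $\beta\in\{1/2,1\}$, give this leaf the function $\beta\Theta_j+Y_j$. Let $V^\beta$ be the value of the resulting cascade, which has depth $h+1$.

\begin{lem}\label{lem:tame}
For every outcome of the samples, both cascades are $5\sqrt h\,\gamma$-tame.
\end{lem}
\begin{proof}
There are at most $3mN^h\le e^{\gamma^2}$ nodes. By (Z3), the term added to $Y_j$ at depth $l$ has linear part of length at most $3\rho2^{-l}\gamma$. So every leaf function has $\|\cdot\|_*\le\gamma+6\rho\gamma\le2\gamma$.

Take leaves with indices $j,j'$ below a node $v$ at depth $l\le h$. Let $X$ be the set of coordinates changed by a clipping, for $j$ or for $j'$, on the way to $v$. This includes the clipping at the root. Each clipping changes at most $\gamma^2$ coordinates, so $|X|\le2(h+1)\gamma^2$.

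Outside $X$, the difference $u_j-u_{j'}$ at each depth $l'\le l$ equals $2^{l'}(a_j-a_{j'})$. Taking $l'=l$ shows that $2^l(a_j-a_{j'})$ has length at most $2\gamma$ outside $X$.

The terms added at depths less than $l$ use the same samples for both leaves. By (Z3), outside $X$ they change each coefficient of the difference by at most $3\rho h=1/4$ times the corresponding entry of $|a_j-a_{j'}|$. The later terms contribute length at most $12\rho2^{-l}\gamma\le2^{-l}\gamma$.

So $2^l$ times the difference of the two leaf functions has linear part of length at most $4\gamma$ outside $X$. Its $\|\cdot\|_*^2$ is at most $|X|+16\gamma^2\le25h\gamma^2$.
\end{proof}

\subsection{Accuracy of the cascades}

In the next two lemmas $x$ is an arbitrary fixed point, and the randomness is that of the tree.

\begin{lem}\label{lem:below}
$\Pr[V^\beta(x)<\beta\Theta(x)-2]\le\eps$.
\end{lem}
\begin{proof}
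Condition on the path to a node $v$ at depth $l\le h$, and let $j$ be live at $v$. We show that, except with probability $\eps$,
\begin{equation}\label{eq:below}
V_v\ge\beta\Theta_j+Y_j-2^{1-l}\ln2 .
\end{equation}
The lemma is the case of the root. At depth $h$, \eqref{eq:below} always holds. Let $l<h$, and assume the claim at depth $l+1$.

Draw $\eta$ from the density $Z_{u_j}$. Suppose the minimizer is an index $i$ for which $d=u_i-u_j$ has $|d|>\gamma/2$. By (Z2), this implies $\ip d{\eta-\E\eta}\ge t\rho|d|^2/2$. The left side is a sum of independent terms bounded by $4$, with total variance at most $2t|d|^2$. By Bernstein's inequality, this event has probability at most $e^{-t\rho^2|d|^2/20}\le e^{-3L}$. A union bound over $i$ shows that $j$ stays live with probability at least $26/27$.

Call a child \emph{good} if $j$ is live there and \eqref{eq:below} holds there. Under the actual sampling, the $N$ variables $Z_{u_j}\one_{\rm good}$ are independent. Their mean is at least $\frac{26}{27}(1-\eps)\ge3/4$, and their variance is at most $e^{480L}$ by (Z1). By Chebyshev's inequality, their average is at least $1/2$ except with probability $\eps$. In that case
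\[e^{2^lV_v}\ge\sum_{\text{good children}}e^{2^l(\beta\Theta_j+Y_j)}\frac{Z_{u_j}}{2N}\ge\frac14\,e^{2^l(\beta\Theta_j+Y_j)},\]
which is \eqref{eq:below}.
\end{proof}

\begin{lem}\label{lem:above}
$\E\,e^{V^\beta(x)}\le e^{\beta\tilde\Theta(x)+1}$.
\end{lem}
\begin{proof}
Let $\zeta'$ be an independent copy of $\zeta$. For a node $v$ at depth $l\le h$, put
\[U_v=1+\E_{\zeta'}\max_{j\in I}\big[\beta\Theta_j+Y_j+3\rho(h-l)2^{-l}\ip{u_j}{\zeta'}\big].\]
We show that $\E\,e^{2^lV_v}\le e^{2^lU_v}$, conditionally on the path to $v$. At depth $h$ this holds because $2^{-h}\ln m\le1$.

Let $l<h$, and let $v'$ be a child of $v$ made from the sample $\eta$. By Cauchy--Schwarz and induction, $\E[e^{2^lV_{v'}}\mid\eta]\le e^{2^lU_{v'}}$. Each entry of $u_j'/2$ is a nondecreasing $1$-Lipschitz function of the same entry of $u_j$. So Lemma~\ref{lem:twopoint}(a) lets us replace $u_j'/2$ by $u_j$ in $U_{v'}$. After also enlarging $I'$ to $I$, we get
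\[2^lU_{v'}\le2^l-\ln N+\E_{\zeta'}\max_{j\in I}\big[2^l(\beta\Theta_j+Y_j)+3\rho(h-l-1)\ip{u_j}{\zeta'}+\ln Z_{u_j}(x,\eta)\big].\]
Exponentiate, average over $\eta$ using Lemma~\ref{lem:twopoint}(b), and sum over the $N$ children. This gives
\[\ln\E\,e^{2^lV_v}\le2^l+\E_{\zeta,\zeta'}\max_{j\in I}\big[2^l(\beta\Theta_j+Y_j)+3\rho\ip{u_j}{\zeta+(h-l-1)\zeta'}\big].\]
The vector $\zeta+(h-l-1)\zeta'$ is a convex combination of $(h-l)\zeta$ and $(h-l)\zeta'$. By convexity, the right side is at most $2^lU_v$.

At the root the noise has coefficient $3\rho h=1/4\le\beta$. Convexity and $\Theta\le\tilde\Theta$ give $U_{\rm root}\le1+\beta\tilde\Theta(x)$.
\end{proof}

\subsection{Final analysis}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $k$ and $\Lambda$ be given by Theorem~\ref{th:cascade} for depth $h+1$, $\Gamma=5\sqrt h\,\gamma$ and error $\eps$. Then $k=O(L^2\eps^{-4}\ln^{10}(L/\eps))$. Let $\nu$ be $k$-wise independent. Put $G=2V^{1/2}$. Below, $\Pr_\nu$ refers to $x\sim\nu$ together with an independent tree, and similarly for $\Pr_\mu$.

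We first claim that for $X\in\{V^1,G\}$ and $|y|\le\gamma^2$,
\begin{equation}\label{eq:cdf}
\big|\Pr\nolimits_\nu[X>y]-\mu(\Theta>y)\big|=O(\eps).
\end{equation}
Let $r=\eps\gamma/\sqrt L=C_1\sqrt L\ln(L/\eps)$. For large $C_1$, this exceeds both $\Lambda$ and $4+2\ln(1/\eps)$. By Lemma~\ref{lem:drift} and Markov's inequality,
\[\mu(\tilde\Theta>\Theta+r)\le\sqrt2\,tL/\eps=O\big(h^2L^2/(\eps\gamma^2)\big)\le\eps .\]
Combining this with Lemmas~\ref{lem:below} and~\ref{lem:above} gives $\Pr_\mu[|X-\Theta|>2r]\le3\eps$.

For each fixed tree, apply Theorem~\ref{th:cascade} to $(\mu,\nu)$ and to $(\nu,\mu)$. This shifts the level of $X$ by at most $2\Lambda\le2r$. So the left side of \eqref{eq:cdf} is at most $4\eps+\mu(|\Theta-y|\le4r)$. This is $O(\eps)$ by \eqref{eq:anti}.

\emph{Not too many violations.} By Lemma~\ref{lem:below}, \eqref{eq:cdf} and \eqref{eq:anti},
\[\nu(\Theta>0)\le\Pr\nolimits_\nu[V^1>-2]+\eps\le\mu(\Theta>0)+O(\eps).\]

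\emph{Not too few violations.} At each leaf, the function of the cascade $V^1$ exceeds that of $V^{1/2}$ by at most $\Theta/2$. Soft maxima are monotone and commute with adding a common term. Hence, everywhere,
\begin{equation}\label{eq:two}
2V^1\le G+\Theta .
\end{equation}
By Lemma~\ref{lem:below}, $\Theta\le G+4$ except with probability $\eps$, and then $V^1\le G+2$. So for $0\le y\le\gamma^2/2$, \eqref{eq:cdf} and \eqref{eq:anti} give
\begin{equation}\label{eq:gap}
\Pr\nolimits_\nu[V^1\le y<G]\le\Pr\nolimits_\nu[G>y]-\Pr\nolimits_\nu[V^1>y+2]+\eps=O(\eps).
\end{equation}

By Lemma~\ref{lem:above} and the pointwise bound in Lemma~\ref{lem:drift}, $V^1\le\Theta+\gamma^2/4$ except with probability $\eps$. Suppose that this holds, and that $\Theta\le0$ and $V^1>1$. Let $y$ be the power of two in $[V^1,2V^1)$. Then $2\le y\le\gamma^2/2$, and \eqref{eq:two} gives $V^1\le y<G$. Summing \eqref{eq:gap} over the $O(\log\gamma)$ possible values of $y$, we obtain
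\[\nu(\Theta>0)\ge\Pr\nolimits_\nu[V^1>1]-O(\eps\log\gamma)\ge\mu(\Theta>0)-O(\eps\log\gamma).\]

Thus $|\nu(P)-\mu(P)|=O(\eps\log\gamma)$. Take $\eps=c\,\delta/\ln(3L/\delta)$ for a small constant $c$. The error is then at most $\delta$, and $k=O(\delta^{-4}L^2\ln^{14}(3L/\delta))$.
\end{proof}

\section{A matching lower bound}

We work in Gaussian space first and then pass to the cube. Let $\mathsf N$ denote the standard Gaussian measure, and let $\varphi$ be its density on $\R^D$.

\begin{prop}\label{prop:gauss}
There is a constant $c_1>0$ such that the following holds for large $D$ and $k=\lfloor c_1D^2\rfloor$. There is an intersection $P_0$ of $e^{O(D\log D)}$ closed halfspaces with $\mathsf N(P_0)\ge0.98$, such that every polynomial $q\le\one_{P_0}$ of degree at most $k$ has $\E_{\mathsf N}q<0.1$.
\end{prop}
\begin{proof}
Put $\xi_0=10\sqrt k$. By the Minkowski--Hlawka theorem \cite{Cas}, there is a lattice $\mathcal L^\circ\subset\R^D$ with no nonzero vector shorter than $\xi_0$, whose covolume is at most the volume of a ball of radius $\xi_0$. A ball of radius $R$ has volume at most $(R\sqrt{2\pi e/D})^D$. So the lattice
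\[\mathcal L=\{y:\ip y\xi\in2\pi\mathbb Z\text{ for all }\xi\in\mathcal L^\circ\}\]
has covolume $v\ge(\sqrt D/\xi_0)^D$. For $s\in\R^D$, let $\omega_s$ give mass $v\varphi(y)$ to each $y\in\mathcal L+s$.

\emph{Moments.} Let $H_\alpha$ be the orthonormal Hermite polynomials. Poisson summation gives
\[\int H_\alpha\,d\omega_s=\sum_{\xi\in\mathcal L^\circ}e^{i\ip\xi s}\frac{(-i\xi)^\alpha}{\sqrt{\alpha!}}e^{-|\xi|^2/2}.\]
The term $\xi=0$ is the Gaussian value. We have $\sum_{|\alpha|\le k}\xi^{2\alpha}/\alpha!\le2^ke^{|\xi|^2/2}$. By packing, at most $(2r+3)^D$ points of $\mathcal L^\circ$ have length less than $(r+1)\xi_0$. So the vector of errors, over $|\alpha|\le k$, has length at most
\begin{equation}\label{eq:herm}
2^{k/2}\sum_{r\ge1}(2r+3)^De^{-25kr^2}\le e^{-20k}.
\end{equation}
In particular, every $\omega_s$ has total mass $1\pm e^{-20k}$.

\emph{One block.} Let $\Sigma=\{2D<|y|^2\le2D+1\}$ and $p=\mathsf N(\Sigma)$. For large $D$, Stirling's formula gives $e^{-D}\le p\le e^{-D/10}$. Beyond $2D$, the $\chi^2_D$ density has logarithmic derivative in $[-1/2,-1/4]$. Hence $\mathsf N(|y|^2>2D+40)\le7e^{-10}p$.

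The average of $\omega_s(\Sigma)$ over a fundamental domain is $p$, so we may fix $s$ with $\omega_s(\Sigma)\ge p$. Let $\omega$ be $\omega_s$ normalized to a probability measure. Put
\[Y=(\mathcal L+s)\cap\Sigma,\qquad Q=\{x:\ip yx\le2D\text{ for all }y\in Y\}.\]
The set $Q$ misses $Y$, so $\omega(Q)\le1-p/2$. Each point of $Y$ has $\omega_s$-mass $e^{-O(D\log D)}$, so $|Y|\le e^{O(D\log D)}$.

If $x\notin Q$, then some $y\in Y$ has $|x-y|^2\le|x|^2-2D+1$. So either $|x|^2>2D+40$, or $x$ is within distance $7$ of $\mathcal L+s$. The second event has Gaussian measure at most
\[\frac1v\int_{|u|\le7}\omega_{s+u}(\R^D)\,du\le2\big(7\sqrt{2\pi e}\,\xi_0/D\big)^D\le e^{-2D}\]
when $c_1$ is small. Hence $\mathsf N(Q^c)\le p/1000$.

\emph{Many blocks.} Let $B=\lceil10/p\rceil$ and $P_0=Q^B\subseteq\R^{DB}$. This polytope has $B|Y|=e^{O(D\log D)}$ facets. It satisfies $\mathsf N(P_0)\ge0.98$ and $\omega^{\otimes B}(P_0)\le e^{-5}$.

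Suppose $q\le\one_{P_0}$ has degree at most $k$ and $\E_{\mathsf N}q\ge0.1$. Since $q\le1$, we have $\E_{\mathsf N}|q|\le2$. By Lemma~\ref{lem:hyper}, $q$ has $L^2(\mathsf N)$ norm at most $2e^k$. Expanding $q$ in Hermite polynomials and using \eqref{eq:herm},
\[\big|\E_{\omega^{\otimes B}}q-\E_{\mathsf N}q\big|\le2e^k\big((1+4e^{-40k})^B-1\big)^{1/2}=o(1).\]
This contradicts $\E_{\omega^{\otimes B}}q\le e^{-5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Choose $D=\Theta(\log m/\log\log m)$ so that $P_0$ has at most $m$ facets. Replace each Gaussian coordinate by a normalized sum of $N$ new bits, and call the resulting polytope $P_N$. By the central limit theorem, $\mu(P_N)\to\mathsf N(P_0)$.

Suppose that, for all large $N$, every $k$-wise independent $\nu$ has $\nu(P_N)\ge0.1$. Fact~\ref{fact:kwise} gives polynomials $q_N\le\one_{P_N}$ of degree at most $k$ and mean at least $0.1$. After averaging over permutations within each group of $N$ bits, $q_N$ is a polynomial of degree at most $k$ in the normalized sums.

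We have $\E|q_N|\le2$, and the sums converge to Gaussians together with all their moments. So the coefficients of $q_N$ stay bounded, and a subsequence converges to a polynomial $q$ with $\E_{\mathsf N}q\ge0.1$. The possible values of the sums become dense and $P_0$ is closed, so $q\le\one_{P_0}$. This contradicts Proposition~\ref{prop:gauss}.
\end{proof}

\appendix
\section{Proofs from Section~\ref{sec:prelim}}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
By Lemma~\ref{lem:hyper} and Markov's inequality for $\ell^{2R}$, we have $\nu(T^c)\le(50|a|^2/R)^R\le e^{-4R}$.

For the second claim we may assume that $b$ is real. Let $e_R(u)=\sum_{i\le R}u^i/i!$. For $|u|\le R/5$,
\[|e_R(u)-e^u|\le\sum_{i>R}(e/5)^i\le e^{-R/2}\le e^u/2 .\]
Since $(e_R(\ell)b)^2$ has degree at most $4R$, it follows that
\[\|\one_Te^\ell b\|_\nu\le2\|e_R(\ell)b\|_\nu=2\|e_R(\ell)b\|_\mu .\]
It remains to show that $\|(e_R(\ell)-e^\ell)b\|_\mu\le\|e^\ell b\|_\mu$. By H\"older's inequality and Lemma~\ref{lem:hyper},
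\[\|(e_R(\ell)-e^\ell)b\|_\mu\le\|b\|_4\sum_{i>R}\frac{\|\ell\|_{4i}^i}{i!}\le3^{R/2}\|b\|_\mu\sum_{i>R}\Big(\frac{2e|a|}{\sqrt i}\Big)^i\le3^{R/2}15^{-R}\|b\|_\mu .\]
On the other hand,
\[\|b\|_\mu^2\le\|e^\ell b\|_\mu\|e^{-\ell}\|_4\|b\|_4\le e^{2|a|^2}3^{R/2}\|e^\ell b\|_\mu\|b\|_\mu .\]
The claim follows because $e^{2|a|^2}5^{-R}\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LO}]
Let $q=\lfloor\gamma^2/(36r^2)\rfloor$. The bound is trivial if $q<400L$, so assume otherwise. Assign the coordinates to $q$ buckets independently and uniformly at random.

Fix $j$ such that the linear part $a$ of $\Theta_j$ has $\|a\|_*\ge\gamma$. Give coordinate $i$ the weight $\min(1,a_i^2)$, and call a bucket \emph{heavy} if its weight is at least $9r^2$. If fewer than $q/2$ buckets are heavy, then some $\lceil q/2\rceil$ buckets have total weight less than $\gamma^2/4$. This is at most half of their expected weight. By the Chernoff bound and a union bound, this has probability at most $2^qe^{-\gamma^2/16}\le e^{-q}$.

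By the Paley--Zygmund inequality, the sum of $a_ix_i$ over a heavy bucket is less than $-r$ with probability at least $3/32$. These events are independent given the buckets. So, except with probability $2e^{-q/200}$, at least $q/50$ buckets have such a sum. A union bound over $j$ leaves a failure probability of at most $e^{-q/400}$.

Suppose that there is no failure and that the event in the lemma occurs. Then $x$ lies in the polytope $\{\Theta\le r\}$. For at least $q/50$ buckets, negating the bucket raises the maximizing $\Theta_j$ by more than $2r$, and so leaves this polytope.

Now generate $x$ as a uniform vector multiplied by one uniform sign per bucket. As a function of these $q$ signs, the polytope still has $m$ facets. By Theorem~\ref{th:kane}, the expected number of buckets whose negation changes membership is $O(\sqrt{qL})$. So the probability of the event is at most $e^{-q/400}+O(\sqrt{L/q})=O(r\sqrt L/\gamma)$.
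\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twopoint}]
(a) We change one coordinate at a time, conditioning on $b$ and on the other coordinates. So let $n=1$ and let $b$ be fixed. Let $\zeta$ take its positive and negative values with probabilities $p_+$ and $p_-$, and put $z=s\,\E\max(\zeta,0)$. The left side is
\[\max_{j,j'}\big[p_+b_j+p_-b_{j'}+z(\varphi(u_j)-\varphi(u_{j'}))\big].\]
The right side is the same expression without $\varphi$. If $u_j\ge u_{j'}$, removing $\varphi$ does not decrease the term. Otherwise the term is at most $\max(b_j,b_{j'})$, which the right side attains at $(j,j)$ or $(j',j')$.

(b) First let $n=1$ and let $b$ be fixed. Let $\zeta^*$ be the value taken with probability $p$, and put $q_j=p(1+\rho u_j\zeta^*)\in[p/2,1/2]$. Since $\E\zeta=0$, the inequality reads
\[\max_{j,j'}\ln\big(q_je^{b_j}+(1-q_{j'})e^{b_{j'}}\big)\le\max_{j,j'}\big[pb_j+(1-p)b_{j'}+3(q_j-q_{j'})\big].\]
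The right side is at least $\max_jb_j$. So it suffices to consider a pair whose term on the left exceeds $b^*=\max(b_j,b_{j'})$. For such a pair, $d=q_j-q_{j'}>0$, and
\[q_je^{b_j}>q_{j'}e^{b_{j'}},\qquad(1-q_{j'})e^{b_{j'}}>(1-q_j)e^{b_j}.\]
These give $b_{j'}-b_j\le2d/p$ and $b_j-b_{j'}\le2d$. Hence $pb_j+(1-p)b_{j'}\ge b^*-2d$. The term on the left is at most $b^*+\ln(1+d)\le b^*+d$, which proves this case.

Next let $n=1$ and let $b$ be random. Write $\E_b\max_j$ as a maximum over rules $j=j(b)$. For each rule, concavity gives
\[\E_b\big[b_j+\ln(1+\rho u_j\zeta)\big]\le\E_bb_j+\ln\big(1+\rho\,\zeta\,\E_bu_j\big).\]
Apply the previous case to the pairs $(\E_bb_j,\E_bu_j)$, indexed by rules. Its right side is $\E\max_j[b_j+3\rho u_j\zeta]$, as required.

For general $n$, fix $\zeta_1,\dots,\zeta_{n-1}$ and apply the one-dimensional case to $\zeta_n$. Then absorb $3\rho u_{jn}\zeta_n$ into the random vector $b$, and repeat.
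\end{proof}

\end{document}
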